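\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remar}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\cT}{\mathcal T}
\newcommand{\lam}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Weight multiplicities and dimensions of irreducible representations of simple algebraic groups, up to bounded factors}
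\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give product formulas for the dimension and for every weight multiplicity of a $p$-restricted irreducible representation of a simple algebraic group. They are correct up to a factor which depends only on the root system, and not on the characteristic or on the weights. The exponents are Gelfand--Kirillov dimensions of highest weight modules for complex Lie algebras. As applications we obtain the optimal lower bound for the largest weight multiplicity in terms of the highest weight, and the order of growth of the number of restricted irreducible representations of bounded dimension.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G$ be a simply connected semisimple algebraic group over an algebraically closed field $F$ of characteristic $p\ge0$. Let $T$ be a maximal torus of $G$ and $\Phi$ the root system, of rank $n$. Write $L(\lam)$ for the irreducible module of highest weight $\lam$, and $m_\lam(\mu)$ for the multiplicity of $\mu$ in it.

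The numbers $m_\lam(\mu)$ determine the centralizer of $T$ in ${\rm SL}(L(\lam))$, and for this reason they enter into the study of subgroups of classical groups. The modules for which they are all at most $1$ were found by Seitz \cite{Se} and by Zalesskii and Suprunenko \cite{ZS}. Testerman and Zalesski \cite{TZ} removed the condition on the zero weight, in order to classify maximal subgroups containing a regular torus. They also suggested that weight multiplicities in characteristic $p$ might be connected with those of infinite-dimensional modules for complex Lie algebras, such as the modules studied in \cite{BBL}. A related observation appears in \cite{BOS}. Behind these classifications lies the following question.

\medskip
\noindent\emph{Problem} 1. Find the order of magnitude of $\dim L(\lam)$ and of each $m_\lam(\mu)$, uniformly in $\lam$, $\mu$ and $p$.
\medskip

We solve this problem for $p$-restricted $\lam$, and the solution establishes a connection of the kind suggested in \cite{TZ}. Other highest weights are treated in Remark~\ref{rem:St}. We write $A\lesssim B$ if $A\le cB$ for a constant $c$ depending only on $\Phi$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

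The answer depends on the residues of $\lam+\rho$ modulo $p$. For $\al\in\Phi$, let $x_\al$ be the integer in $(-p/2,p/2]$ which is congruent to $\pr{\lam+\rho}{\al^\vee}$ modulo $p$. If $p=0$, put $x_\al=\pr{\lam+\rho}{\al^\vee}$. For $J\subset I=\{1,\dots,n\}$, let $\Phi_J$ be the subsystem generated by the simple roots $\al_i$ with $i\in J$, and let $N_J$ be its number of positive roots.

\begin{defi}\label{def:main}
A real number $t\ge1$ is \emph{admissible} for $\lam$ if no $|x_\al|$ lies in $(t,4t]$ and, in case $p>0$, if also $8t<p$. Let $\cT$ be the set of admissible numbers. For $t\in\cT$ and $J\subset I$, the set
$$\Psi_J(t)=\{\al\in\Phi_J: |x_\al|\le t\}$$
is a root system (Lemma~\ref{lem:adm}), with positive system $\Psi_J(t)\cap\Phi^+$. Let $w_J(t)$ be the element of its Weyl group whose inversions are the positive roots $\al\in\Psi_J(t)$ with $x_\al>0$. We put
$$g_J(t)=N_J-\ba(w_J(t)),$$
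where $\ba$ is Lusztig's $a$-function \cite{Lu} on this Weyl group.
\end{defi}

\begin{theo}\label{thm:main}
Let $\lam$ be a $p$-restricted dominant weight.
\begin{enumerate}
\item[\rm(1)] We have
$$\dim L(\lam)\asymp\exp\int_{\cT}g_I(t)\,\frac{dt}{t}.$$
\item[\rm(2)] Let $\mu=\lam-\sum b_i\al_i$ be a dominant weight of $L(\lam)$, and put $J(t)=\{i: b_i\ge t\}$. Then
$$m_\lam(\mu)\asymp\exp\int_{\cT}\bigl(g_{J(t)}(t)-|J(t)|\bigr)\,\frac{dt}{t}.$$
\end{enumerate}
\end{theo}

The integrands are step functions with a bounded number of steps. So, up to a bounded factor, each right-hand side is a product of integer powers of $p$ and of the non-zero numbers among the $|x_\al|$ and $b_i$. The expression $N_J-\ba(w)$ is the one which gives the Gelfand--Kirillov dimension of a simple highest weight module over $\C$. Informally, the theorem says that at distance $t$ from its highest weight, $L(\lam)$ grows like a complex highest weight module whose integral roots are those with $|x_\al|\le t$. In type $A$ the exponents are computed by Schensted insertion (Remark~\ref{rem:A}).

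Now let $G$ be simple, with Coxeter number $h$ and dual Coxeter number $h^\vee$. Put $M(\lam)=\max_\mu m_\lam(\mu)$ and $\|\lam\|=\max_i\pr{\lam+\rho}{\al_i^\vee}$.

\begin{corol}\label{cor:max}
Let $G$ be simple and let $\lam$ be $p$-restricted.
\begin{enumerate}
\item[\rm(1)] $\displaystyle M(\lam)\asymp\frac{\dim L(\lam)}{\|\lam\|^{n}}\asymp\exp\int_{\cT\cap[1,\|\lam\|]}\bigl(g_I(t)-n\bigr)\frac{dt}t$.
\item[\rm(2)] $\dim L(\lam)\gtrsim\|\lam\|^{h^\vee-1}$ and $M(\lam)\gtrsim\|\lam\|^{h^\vee-1-n}$. For every $\Phi$, these exponents are best possible.
\end{enumerate}
\end{corol}

\begin{table}[ht]
$$\begin{array}{|l|c|c|c|c|c|c|c|c|}\hline
\Phi&A_n,\ C_n&B_n\ (n\ge3)&D_n\ (n\ge4)&E_6&E_7&E_8&F_4&G_2\\\hline
h^\vee-1&n&2n-2&2n-3&11&17&29&8&3\\\hline
h^\vee-1-n&0&n-2&n-3&5&10&21&4&1\\\hline
\end{array}$$
\caption{The exponents in Corollary~\ref{cor:max}(2)}\label{tab:exp}
\end{table}

The exponents are listed in Table~\ref{tab:exp}. If $\Phi$ is not of type $A$ or $C$, it follows that for each $d$ only finitely many weights $\lam$ are $p$-restricted with $M(\lam)\le d$ for some $p$. This accounts for the fact that, in fixed rank, the tables of \cite{TZ} contain unbounded highest weights only in types $A$ and $C$. For large $p$, the modules with $M(\lam)\le d$ are described in all types in Proposition~\ref{prop:bdd}.

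Our second application concerns the number $R_k(G)$ of $p$-restricted irreducible modules of dimension at most $k$.

\begin{corol}\label{cor:growth}
Let $G$ be simple and $p>0$. Then $\dim L(\lam)\gtrsim\prod_{\al>0}\max(1,|x_\al|)$ for every $p$-restricted $\lam$. Moreover, for all $k\ge1$,
$$R_k(G)\asymp\min\bigl(k^{2/h},\,p^n\bigr).$$
\end{corol}

The exponent $2/h$ is the one found in characteristic $0$ by Larsen and Lubotzky \cite{LL}. In characteristic $p$, Guralnick, Larsen and Tiep \cite{GLT} proved that $R_k(G)\le k^{3.8}$. Their bound, unlike ours, involves no constant depending on the rank.

We now compare Theorem~\ref{thm:main} with earlier work. The character of $L(\lam)$ is given by Lusztig's formula when $p$ is very large (see \cite{Fi,Wi}), and by $p$-Kazhdan--Lusztig polynomials in a wider range \cite{RW}. These formulas involve a great deal of cancellation, and do not display the size of the result. The closest result known to us is due to Bezrukavnikov and Losev \cite{BL}. They fix a regular rational central character and reduce it modulo large primes. The dimension of a simple module is then a polynomial in $p$, and they determine its degree in terms of two-sided cells. Their work also covers non-zero $p$-characters. For restricted modules, it corresponds to the case of Theorem~\ref{thm:main}(1) in which each $|x_\al|$ is either bounded or of order $p$. On the side of weight multiplicities, lower bounds for $M(\lam)$ in terms of the rank are given in \cite{BOS} and in the papers cited there, and the modules with $M(\lam)=2$ in characteristic $0$ are listed in \cite{Za}.

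The constants in our results are not explicit, since one step is a compactness argument. For a single prime $p$ there are only finitely many restricted weights, so the content of Theorem~\ref{thm:main} lies in its uniformity.

The proof does not use Lusztig's character formula. We study the total multiplicity of the weights in a box with one corner at $\lam$. In Section~\ref{sec:growth} we show that the rate at which this quantity grows is essentially unchanged by passing to a Levi subgroup, or by translating $\lam$. The tool is an adaptation to Lie algebra modules of Petridis's proof of Pl\"unnecke's inequality \cite{Pe}; linear versions for associative algebras were given by Lecouvey \cite{Le}. In Section~\ref{sec:dim} we use translation to make the small residues bounded, and then compare with characteristic $0$. In Section~\ref{sec:mult} we pass from boxes to single weights. The corollaries are proved in Section~\ref{sec:appl}.

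\medskip
\noindent{\bf Notation.} We write $\N$ for the set of non-negative integers, $X(T)$ for the weight lattice, $W$ for the Weyl group, and $N=|\Phi^+|$. The fundamental weights and coweights are $\om_i$ and $\om_i^\vee$. We fix a $W$-invariant norm on $X(T)\otimes\R$, and $O(1)$ denotes a number or vector bounded in terms of $\Phi$. The coefficient of $\al_i$ in $\beta\in\Z\Phi$ is $\beta_i$; note that $|\beta_i|\le6$ if $\beta$ is a root. The Lie algebra of $G$ is $\g=\n^-\oplus\mathfrak h\oplus\n^+$, with root vectors $e_\al$, and $U_k$ is the space of elements of degree at most $k$ in its enveloping algebra $U(\g)$. For $J\subset I$, the subsystem subgroup with root system $\Phi_J$ is $G_J$, and $\n_J^-=\n^-\cap{\rm Lie}(G_J)$. The affine Weyl group $W_p$ is generated by the reflections in the hyperplanes $\pr{\cdot}{\al^\vee}=jp$, for $\al\in\Phi$ and $j\in\Z$. Finally, $L_\C(\eta)$ is the simple module of highest weight $\eta$ for the complex Lie algebra of type $\Phi$, where $\eta$ is any complex weight.

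\section{Initial reductions}\label{sec:red}

It suffices to prove Theorem~\ref{thm:main} and its corollaries for primes $p>3$. Indeed, the primes $2$ and $3$ contribute only finitely many cases. If $p=0$ and $\lam$ is given, then the character of $L(\lam)$ and the integrals in question are the same as in any sufficiently large characteristic. So from now on $p>3$, the weight $\lam$ is $p$-restricted, and $V=L(\lam)$, with highest weight vector $v^+$.

We use the following known results.

\begin{theo}\label{thm:known}
\begin{enumerate}
\item[\rm(1)] {\rm(Curtis; \cite[II.3.15]{Ja})} $V$ is a simple $\g$-module.
\item[\rm(2)] {\rm(Smith; \cite[II.2.11]{Ja})} For $J\subset I$, the sum $V_J$ of the weight spaces $V_{\lam-\beta}$ with $\beta\in\Z\Phi_J$ is the irreducible $G_J$-module whose highest weight is the restriction of $\lam$.
\item[\rm(3)] {\rm(Premet \cite{Pr})} An element of $\lam+\Z\Phi$ is a weight of $V$ if and only if its dominant conjugate is at most $\lam$.
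\item[\rm(4)] {\rm(Linkage and Weyl's formula; \cite[II.5.10, II.6.13]{Ja})} The product $\ch V\cdot\prod_{\al>0}(1-e^{-\al})$ is a linear combination of terms $e^\nu$ with $\nu+\rho\in W_p(\lam+\rho)$.
\item[\rm(5)] {\rm(Translation; \cite[II.7.15]{Ja})} If $\lam+\rho$ and $\lam'+\rho$ lie in the same facet for $W_p$, then $L(\lam')$ is a direct summand of $V\otimes L(\nu)$, where $\nu$ is the dominant conjugate of $\lam'-\lam$.
\item[\rm(6)] {\rm(Lusztig; see \cite[Proposition 3.8]{BX})} Let $\eta$ be a complex weight and let $\Psi=\{\al\in\Phi:\pr{\eta+\rho}{\al^\vee}\in\Z\}$. Let $w$ be the element of the Weyl group of $\Psi$ whose inversions are the positive roots $\al\in\Psi$ with $\pr{\eta+\rho}{\al^\vee}>0$. Then $\GK L_\C(\eta)=N-\ba(w)$.
\end{enumerate}
\end{theo}

In (6), and in Definition~\ref{def:main}, one may equally well use $w^{-1}$, since $\ba(w)=\ba(w^{-1})$.

\begin{lemma}\label{lem:adm}
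\begin{enumerate}
\item[\rm(1)] For $t\in\cT$, the set $\Psi_J(t)$ is a root system, and on it $x_\al$ is a linear function of $\al^\vee$.
\item[\rm(2)] $\cT$ is a union of at most $N+1$ intervals, and $\Psi_J(t)$ is constant on any interval contained in $\cT$. For each fixed $c$, the complement of $\cT$ in $[1,cp]$ has bounded measure with respect to $dt/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\al,\beta\in\Psi_J(t)$. The integer $x_\beta-\pr{\al}{\beta^\vee}x_\al$ has absolute value at most $4t<p/2$, so it equals $x_{s_\al\beta}$. As $t$ is admissible, its absolute value is at most $t$. Thus $\Psi_J(t)$ is closed under its reflections. The same identity shows that the linear function which agrees with $x$ on a base agrees with it on all roots. Part (2) holds because $\cT$ is obtained from $[1,p/8)$ by removing the intervals $[\,|x_\al|/4,|x_\al|\,)$.
\end{proof}

For $b=(b_1,\dots,b_n)\in[1,\infty)^n$, let $V[b]$ be the sum of the weight spaces $V_{\lam-\beta}$ with $\beta_i<b_i$ for all $i$. Put
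$$H(b)=\dim V[b],\qquad V_J[b]=V_J\cap V[b],\qquad H_J(b)=\dim V_J[b].$$
A real number $t$ in place of $b$ stands for $(t,\dots,t)$. We write $H_\lam$ for $H$ when the highest weight needs to be indicated. Note that $H(1)=1$, and that $V=V[c\|\lam\|]$ for a constant $c$, where $\|\lam\|\le p$.

Let $A_J[b]$ be the sum of the weight spaces $U(\n_J^-)_{-\beta}$ with $\beta_i<b_i$ for all $i$. Then $V_J[b]=A_J[b]v^+$. The coproduct of $U(\n_J^-)$ maps $A_J[b]$ into $A_J[b]\otimes A_J[b]$.

\begin{lemma}\label{lem:doub}
For every positive integer $k$, we have $H_J(b)\le H_J(kb)\le k^NH_J(b)$.
\end{lemma}

\begin{proof}
The first inequality is clear. Take the associated graded ideal in $S(\n_J^-)$ of the annihilator of $v^+$, and then its initial ideal for a monomial order. The monomials outside this initial ideal have a set of exponents $\Gamma\subset\N^{N_J}$ which is closed under decreasing coordinates. The corresponding ordered monomials in the $e_{-\al}$, applied to $v^+$, form a basis of $V_J$ consisting of weight vectors. The map $m\mapsto\lfloor m/k\rfloor$ sends the elements of $\Gamma$ counted by $H_J(kb)$ to elements counted by $H_J(b)$, and its fibres have at most $k^N$ elements.
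\end{proof}

\begin{lemma}\label{lem:gen}
Let $c,t\ge1$ and $k=\lfloor2nct\rfloor$. If $Y$ is a non-zero subspace of $V[t]$, then
$$V[ct]\subset U_kY\subset V[13nct].$$
\end{lemma}

\begin{proof}
Take $0\ne y\in Y$. Among the non-zero weight components of $y$, choose one, of weight $\lam-\beta$, for which the height of $\beta$ is maximal. As $V$ is a simple $\g$-module, some $u\in U(\n^+)_\beta$ maps this component to $v^+$. The element $u$ kills all other components, so $uy=v^+$. Now $u$ has degree less than $nt$, and the elements of $A_I[ct]$ have degree less than $nct$. This gives the first inclusion. The second holds because $t+6k\le13nct$.
\end{proof}

\section{Growth of subspaces of an irreducible module}\label{sec:growth}

For subspaces $A$ of an enveloping algebra and $X$ of a module, $AX$ denotes the span of the products. The choice of a minimizing subspace in the next lemma is the idea of \cite{Pe}.

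\begin{lemma}\label{lem:Pet}
Let $\n$ be a Lie algebra. Let $A\subset U(\n)$ be a finite-dimensional subspace which the coproduct maps into $A\otimes U(\n)$. Let $X$ be a non-zero finite-dimensional subspace of an $\n$-module $M$. Then there is a non-zero subspace $Y\subset X$ with the following property. If $E$ is a finite-dimensional $\n$-module with trivial composition factors, $\phi:M\otimes E\to M'$ is a homomorphism of $\n$-modules, and $Z=\phi(Y\otimes E)$, then
$$\dim AZ\le\frac{\dim AX}{\dim X}\,\dim Z.$$
\end{lemma}

\begin{proof}
Choose a non-zero $Y\subset X$ for which $\kappa=\dim AY/\dim Y$ is minimal. Then $\kappa\le\dim AX/\dim X$, and $\dim AY'\ge\kappa\dim Y'$ for every subspace $Y'\subset Y$.

Let $K=\ker\phi\cap(Y\otimes E)$, and let $0=E_0\subset E_1\subset\cdots$ be a composition series of $E$. Identify the $\n$-module $M\otimes(E_j/E_{j-1})$ with $M$, and let $K_j\subset Y$ be the image of $K\cap(M\otimes E_j)$ in it. The image of $AK\cap(M\otimes E_j)$ contains $AK_j$. Hence
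$$\dim AK\ge\sum_j\dim AK_j\ge\kappa\sum_j\dim K_j=\kappa\dim K.$$
We have $AK\subset A(Y\otimes E)\subset AY\otimes E$. Also $\phi$ kills $AK$ and maps $A(Y\otimes E)$ onto $AZ$. Therefore
$$\dim AZ\le\dim AY\dim E-\dim AK\le\kappa(\dim Y\dim E-\dim K)=\kappa\dim Z.\qedhere$$
\end{proof}

We shall take $\n=\n_J^-$ and $A=A_J[b]$, and $E$ will be a finite-dimensional $G$-module. Its composition factors as an $\n$-module are trivial, since $\n$ lowers weights. In particular we may take $E=U_k$ with the adjoint action. The action map $V\otimes U_k\to V$ is then a homomorphism of $\g$-modules.

\begin{propo}\label{prop:Levi}
Let $J\subset I$ and $t\ge1$. Suppose that $b_i\ge t$ for $i\in J$ and $b_i=t$ for $i\notin J$. Then
$$\frac{H(b)}{H(t)}\asymp\frac{H_J(b)}{H_J(t)}.$$
\end{propo}

\begin{proof}
Put $A=A_J[b]$. We first show that $V[b]\subset A\,V[6nt]$. The space $V[b]$ is spanned by vectors $auv^+$, where $a\in A$ and $u$ is a product of root vectors $e_{-\al}$ with $\al\in\Phi^+\setminus\Phi_J$. Each such $\al$ involves a simple root $\al_i$ with $i\notin J$, and $b_i=t$ for these $i$. So $u$ has fewer than $nt$ factors, and $uv^+\in V[6nt]$.

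Apply Lemma~\ref{lem:Pet} to $X=V_J[t]$ in $M=V_J$, noting that $AX\subset V_J[2b]$. Let $\phi:V_J\otimes U_k\to V$ be the action map, with $k$ as in Lemma~\ref{lem:gen} for $c=6n$. Then $Z=U_kY$ satisfies $V[6nt]\subset Z\subset V[78n^2t]$. Hence
$$H(b)\le\dim AZ\le\frac{H_J(2b)}{H_J(t)}\,H(78n^2t).$$
By Lemma~\ref{lem:doub}, this is one of the required inequalities.

For the other, apply Lemma~\ref{lem:Pet} to $X=V[t]$ in $M=V$, noting that $AX\subset V[2b]$. The projection $\pi:V\to V_J$ along the other weight spaces commutes with $\n_J^-$. Let $\phi:V\otimes U_k\to V_J$ be the action map followed by $\pi$, with $k$ as in Lemma~\ref{lem:gen} for $c=1$. Then $Z=\pi(U_kY)$ contains $v^+$ and lies in $V_J[13nt]$. Hence
$$H_J(b)\le\dim AZ\le\frac{H(2b)}{H(t)}\,H_J(13nt),$$
and Lemma~\ref{lem:doub} completes the proof.
\end{proof}

\begin{propo}\label{prop:transl}
Let $1\le s\le t$. Suppose that $\lam+\rho$ and $\lam'+\rho$ lie in the same facet for $W_p$, and that $|\lam-\lam'|\le cs$. Then $\lam'$ is $p$-restricted and
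$$\frac{H_\lam(t)}{H_\lam(s)}\asymp\frac{H_{\lam'}(t)}{H_{\lam'}(s)},$$
with constants depending only on $\Phi$ and $c$.
\end{propo}

\begin{proof}
The conditions $0<\pr{\lam+\rho}{\al_i^\vee}\le p$ depend only on the facet, so $\lam'$ is $p$-restricted. Put $V'=L(\lam')$. By Theorem~\ref{thm:known}(5), there is a surjective homomorphism $\psi:V\otimes E\to V'$, where $E$ is a $G$-module whose weights have norm at most $cs$. By comparing weights, we find a constant $c_1\ge1$ such that $\psi(V[c_1s]\otimes E)$ contains the highest weight space of $V'$.

Apply Lemma~\ref{lem:Pet} with $A=A_I[t]$ and $X=V[s]$ to the composite
$$V\otimes U_k\otimes E\longrightarrow V\otimes E\longrightarrow V',$$
where $k=\lfloor2nc_1s\rfloor$. By Lemma~\ref{lem:gen}, the space $Z=\psi(U_kY\otimes E)$ contains the highest weight space of $V'$, and lies in $V'[c_2s]$ for a constant $c_2$. Thus
$$H_{\lam'}(t)\le\dim AZ\le\frac{H_\lam(2t)}{H_\lam(s)}\,H_{\lam'}(c_2s).$$
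Now use Lemma~\ref{lem:doub}. The opposite inequality follows by symmetry.
\end{proof}

\section{The dimension of an irreducible module}\label{sec:dim}

In this section we compute $H(b)$ up to a bounded factor. This includes Theorem~\ref{thm:main}(1).

We first recall how the multiplicities depend on the highest weight. Let $R$ be the polynomial ring over $\Z$ in the simple coroots, so that a weight with values in a field defines a homomorphism from $R$ to that field. For $\beta\in\N\Phi^+$, let $B_\beta$ be the matrix of the Shapovalov pairing $U(\n^+)_\beta\times U(\n^-)_{-\beta}\to U(\mathfrak h)$, with respect to ordered monomials in a Chevalley basis. Its entries lie in $R$ and do not depend on the field. A vector of weight $\lam-\beta$ in $V$ is zero exactly when $U(\n^+)_\beta$ kills it, and the same holds in $L_\C(\eta)$. Hence
\begin{equation}\label{eq:Shap}
m_\lam(\lam-\beta)={\rm rank}_F\,B_\beta(\lam),\qquad \dim L_\C(\eta)_{\eta-\beta}={\rm rank}_\C\,B_\beta(\eta).
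\end{equation}

Define $H_\eta(s)$ for $L_\C(\eta)$ in the same way as $H(s)$ for $V$. The boxes are comparable with the terms of the degree filtration, whose dimensions are eventually given by a polynomial. So, with constants depending on $\eta$,
\begin{equation}\label{eq:GK}
H_\eta(s)\asymp s^{\GK L_\C(\eta)}\qquad(s\ge1).
\end{equation}

\begin{lemma}\label{lem:base}
Let $\Psi\subset\Phi$ be a root subsystem, and let $y_\al$ $(\al\in\Psi)$ be integers depending linearly on $\al^\vee$. Let $w$ be the element of the Weyl group of $\Psi$ whose inversions are the positive roots with $y_\al>0$, and put $g=N-\ba(w)$. There is a constant $C$, depending only on $\Phi$, $\Psi$ and $y$, with the following property. Suppose that $1\le s<p$, that $\lam$ is $p$-restricted, and that
$$x_\al\equiv y_\al\pmod p\ \text{ for }\al\in\Psi,\qquad |x_\al|>s\ \text{ for }\al\notin\Psi.$$
Then $C^{-1}s^g\le H_\lam(s)\le Cs^g$.
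\end{lemma}

\begin{proof}
Otherwise there is a sequence of triples $(p_k,\lam_k,s_k)$ satisfying the hypotheses, for which $H_{\lam_k}(s_k)/s_k^g$ tends to $0$ or to $\infty$. By Lemma~\ref{lem:doub} we have $1\le H_{\lam_k}(s)\le\lceil s\rceil^N$. So $s_k\to\infty$, and hence $p_k\to\infty$.

As $R$ is countable, we may pass to a subsequence such that, for each $f\in R$, the value $f(\lam_k)\in\mathbb F_{p_k}$ is either zero for all large $k$ or non-zero for all large $k$. The elements $f$ of the first kind form a prime ideal $\mathfrak p$ with $\mathfrak p\cap\Z=0$. An embedding of $R/\mathfrak p$ in $\C$ defines a complex weight $\eta$.

By construction, $\pr{\eta+\rho}{\al^\vee}$ equals $y_\al$ for $\al\in\Psi$, and is not an integer for $\al\notin\Psi$. So $\GK L_\C(\eta)=g$, by Theorem~\ref{thm:known}(6). Applying the construction to the minors of $B_\beta$ and using \eqref{eq:Shap}, we see that for each fixed $\beta$,
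\begin{equation}\label{eq:agree}
m_{\lam_k}(\lam_k-\beta)=\dim L_\C(\eta)_{\eta-\beta}\quad\text{for all large }k.
\end{equation}

We must extend this to all $\beta$ of height up to a fixed fraction of $s_k$. Put
$$P_k=e^{-\lam_k}\ch L(\lam_k)\prod_{\al>0}(1-e^{-\al}),\qquad P=e^{-\eta}\ch L_\C(\eta)\prod_{\al>0}(1-e^{-\al}).$$
The series $P$ has only finitely many terms, because $\ch L_\C(\eta)$ is a finite linear combination of characters of Verma modules. We claim that there are $D$ and $\ep>0$ such that, for large $k$, no term $e^{-\beta}$ of $P_k$ has height in $(D,\ep s_k]$.

Let $z=\lam_k+\rho$, and let $\zeta\in\R\Psi$ satisfy $\pr{\zeta}{\al^\vee}=y_\al$ for $\al\in\Psi$. Suppose that $e^{-\beta}$ occurs in $P_k$, with $\beta$ of height at most $\ep s_k$. By Theorem~\ref{thm:known}(4), the point $z'=z-\beta$ lies in $W_{p_k}z$. If $\ep$ is small and $k$ is large, our hypotheses show that every reflecting hyperplane of $W_{p_k}$ within distance $|\beta|$ of $z$ has the form
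$$\pr{\cdot}{\al^\vee}=\pr{z}{\al^\vee}-y_\al\qquad(\al\in\Psi),$$
and so passes through $z-\zeta$.

The closure of an alcove meets each orbit only once. So if $z'\ne z$, some reflecting hyperplane strictly separates $z'$ from $z$, and the reflection in it moves $z'$ closer to $z$. As the orbit is discrete, we reach $z$ after finitely many such reflections. All of them fix $z-\zeta$. Therefore $z'$ is at distance $|\zeta|$ from $z-\zeta$, and $|\beta|\le2|\zeta|$. This proves the claim.

Enlarge $D$ so that all terms of $P$ have height at most $D$. By \eqref{eq:agree}, for large $k$ the series $P_k$ and $P$ agree up to height $D$. By the claim they then agree up to height $\ep s_k$. Dividing by the product, we obtain $H_{\lam_k}(\ep s_k/n)=H_\eta(\ep s_k/n)$. By Lemma~\ref{lem:doub} and \eqref{eq:GK}, the ratio $H_{\lam_k}(s_k)/s_k^g$ is therefore bounded above and bounded away from $0$. This is a contradiction.
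\end{proof}

\begin{propo}\label{prop:cube}
For $J\subset I$ and $t\ge1$, we have
$$H_J(t)\asymp\exp\int_{\cT\cap[1,t]}g_J(s)\,\frac{ds}s.$$
\end{propo}

\begin{proof}
The function $H_J$ is constant beyond a fixed multiple of $p$. So by Lemmas~\ref{lem:adm}(2) and~\ref{lem:doub}, it suffices to prove that
\begin{equation}\label{eq:scale}
H_J(t)/H_J(s)\asymp(t/s)^{g_J(s)}\quad\text{whenever }[s,t]\subset\cT.
\end{equation}
Numbers which are admissible for $G$ are also admissible for $G_J$. Hence, by Theorem~\ref{thm:known}(2), we may assume that $J=I$. By Lemma~\ref{lem:doub}, we may also assume that $t/s$ exceeds any prescribed constant. Put $\Psi=\Psi_I(s)=\Psi_I(t)$. Then $|x_\al|\le s$ for $\al\in\Psi$, and $|x_\al|>4t$ for $\al\notin\Psi$.

Choose a base $\Pi$ of $\Psi$ with $x_\beta\ge0$ for all $\beta\in\Pi$. There are only finitely many possibilities for $\Pi$. So there are a positive integer $d=O(1)$ and weights $\varpi_\beta=O(1)$ in $X(T)$ such that $\pr{\varpi_\beta}{\gamma^\vee}=d\delta_{\beta\gamma}$ for $\beta,\gamma\in\Pi$. If $x_\beta=0$, put $y_\beta=0$. Otherwise, let $y_\beta\in\{1,\dots,d\}$ be congruent to $x_\beta$ modulo $d$. Extend $y$ linearly to the coroots of $\Psi$, and set
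$$\lam'=\lam+\sum_{\beta\in\Pi}\frac{y_\beta-x_\beta}{d}\,\varpi_\beta.$$
Then $|\lam'-\lam|\lesssim s$, so we may assume that $|\pr{\lam'-\lam}{\al^\vee}|\le t$ for all roots $\al$.

For $\al\in\Psi$, passing from $\lam$ to $\lam'$ replaces the residue $x_\al$ by $y_\al$. These two numbers have the same sign (positive, zero or negative), and $|y_\al|\le|x_\al|$. For $\al\notin\Psi$, the number $\pr{\lam+\rho}{\al^\vee}$ changes by at most $t$, and so stays at distance more than $3t$ from $p\Z$. It follows that $\lam+\rho$ and $\lam'+\rho$ lie in the same facet. Moreover Lemma~\ref{lem:base} applies to $\lam'$, both at $s$ and at $t$, with $g=g_I(s)$. Since there are only finitely many possible pairs $(\Psi,y)$, we get $H_{\lam'}(t)/H_{\lam'}(s)\asymp(t/s)^g$. Now \eqref{eq:scale} follows from Proposition~\ref{prop:transl}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}(1)$]
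Take $J=I$ and $t$ large in Proposition~\ref{prop:cube}.
\end{proof}

\begin{propo}\label{prop:box}
Let $b\in[1,\infty)^n$ and $J(t)=\{i:b_i\ge t\}$. Then
$$H(b)\asymp\exp\int_\cT g_{J(t)}(t)\,\frac{dt}t.$$
\end{propo}

\begin{proof}
We show by induction on $|K|$ that
$$H_K(b)\asymp\exp\int_\cT g_{J(t)\cap K}(t)\,\frac{dt}t$$
for all $K\subset I$. Both sides are $1$ if $K$ is empty. Otherwise choose $i\in K$ for which $s=b_i$ is minimal, and put $J=K\setminus\{i\}$. Proposition~\ref{prop:Levi}, applied to $G_K$, gives
$$H_K(b)\asymp H_K(s)\,H_J(b)/H_J(s).$$
For $t\le s$ we have $J(t)\supset K$, and for $t>s$ we have $J(t)\cap K=J(t)\cap J$. So the result follows from the inductive hypothesis for $H_J(b)$, together with Proposition~\ref{prop:cube} for $H_K(s)$ and $H_J(s)$.
\end{proof}

\section{Multiplicities of individual weights}\label{sec:mult}

We now show that the multiplicity of a dominant weight is comparable to the average multiplicity in the box which it determines. Abbreviate $m_\lam$ to $m$. For $a\in\R_{\ge0}^\Phi$, put $\wt(a)=\sum a_\al\al$. We order $\R_{\ge0}^\Phi$ coordinatewise. For $a\in\N^\Phi$, let $e^a=\prod e_\al^{a_\al}\in U(\g)$, the product being taken in a fixed order.

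\begin{lemma}\label{lem:mono}
Let $\mu$ and $\nu$ be weights of $V$, and let $S\subset\N^\Phi$ be finite. Suppose that for every $a'\in\N^\Phi$ with $\wt(a')=\nu-\mu$ there is $a\in S$ with $a\le a'$. Then
$$m(\mu)\le\sum_{a\in S}m(\mu+\wt(a)).$$
\end{lemma}

\begin{proof}
It suffices to show that no non-zero $v\in V_\mu$ is killed by all the $e^a$ with $a\in S$. Suppose that $v$ is such a vector. The associated graded ideal in $S(\g)$ of its annihilator contains $\mathfrak h$, and also the monomials with exponents in $S$. Hence $V=U(\g)v$ is spanned by the vectors $e^{a'}v$ for which $a'\ge a$ holds for no $a\in S$. None of these has weight $\nu$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\mu$ and $\nu$ be weights of $V$, and put $q=2^{2N}$.
\begin{enumerate}
\item[\rm(1)] $m(\mu)\le C\,m(\nu)$, where $C$ depends only on $\Phi$ and $\nu-\mu$.
\item[\rm(2)] If $0\le\theta\le1/q$, then there is a weight $\mu'=(1-\theta)\mu+\theta\nu+O(1)$ of $V$ with $m(\mu)\le q\,m(\mu')$.
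\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma~\ref{lem:mono} to the set $S$ of minimal elements of $\{a\in\N^\Phi:\wt(a)=\nu-\mu\}$. This set is finite by Dickson's lemma.

(2) Consider the polyhedron $Q=\{a\in\R_{\ge0}^\Phi:\wt(a)=\nu-\mu\}$. A vertex of $Q$ is determined by its support, so there are at most $q$ vertices. Every $a'\in Q$ is the sum of a convex combination of vertices and a vector with non-negative coordinates. Therefore $a'\ge a/q$ for some vertex $a$. So Lemma~\ref{lem:mono} applies to the set $S$ of vectors $\lfloor\theta a\rfloor$, where $a$ runs over the vertices. We have $\wt(\lfloor\theta a\rfloor)=\theta(\nu-\mu)+O(1)$. Now take the largest term in the resulting sum.
\end{proof}

\begin{propo}\label{prop:Harn}
Let $\ep>0$ and $r\ge0$. Suppose that $\mu$, $\mu'$ and $\nu$ are weights of $V$ with
$$|\nu-\mu'-\ep(\mu'-\mu)|\le r.$$
Then $m(\mu)\le C\,m(\mu')$, where $C$ depends only on $\Phi$, $\ep$ and $r$.
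\end{propo}

\begin{proof}
Choose a positive integer $k$ and $\theta\in[0,1/q]$ with $(1-\theta)^k=\ep/(1+\ep)$. Apply Lemma~\ref{lem:step}(2) $k$ times, starting from $\mu$ and keeping $\nu$ fixed. We obtain a weight $\mu''$ of $V$ with $m(\mu)\le q^km(\mu'')$, at bounded distance from $(\ep\mu+\nu)/(1+\ep)$. This last point is within distance $r$ of $\mu'$. So there are boundedly many possibilities for $\mu'-\mu''$, and Lemma~\ref{lem:step}(1) completes the proof.
\end{proof}

To apply this we need a supply of weights around a given dominant weight.

\begin{lemma}\label{lem:room}
Let $\mu=\lam-\sum b_i\al_i$ be a dominant weight of $V$, and put $c=(6n3^N)^{-1}$. If $\gamma\in\Z\Phi$ satisfies $|\gamma_i|\le cb_i$ for all $i$, then $\mu+\gamma$ is a weight of $V$.
\end{lemma}

\begin{proof}
Fix $i$, and for $\xi\in W\om_i^\vee$ put $\sigma(\xi)=\pr{\lam}{\om_i^\vee}-\pr\mu\xi$. By Theorem~\ref{thm:known}(3), we must show that $\pr\gamma\xi\le\sigma(\xi)$ for all such $i$ and $\xi$.

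Each $\xi$ is obtained from $\om_i^\vee$ by $\ell\le N$ steps of the form $\xi\mapsto\xi'=\xi-\pr{\al_k}{\xi}\al_k^\vee$, with $\pr{\al_k}\xi\ge1$. As $\mu$ is dominant, such a step gives
$$\sigma(\xi')\ge\sigma(\xi)+\pr\mu{\al_k^\vee}\ge\sigma(\xi).$$
In particular, $\sigma(\xi)\ge\sigma(\om_i^\vee)=b_i\ge0$. We claim that
$$b_j\le3^\ell\sigma(\xi)\quad\text{whenever }\pr{\al_j}\xi\ne0.$$
This is clear for $\ell=0$. Assume it for $\xi$, and let $\pr{\al_j}{\xi'}\neq0$. If $\pr{\al_j}\xi\ne0$, we are done. If not, then $j$ is adjacent to $k$ in the Dynkin diagram. Since $\lam$ is dominant, we then have $\pr\mu{\al_k^\vee}\ge b_j-2b_k$. Hence
$$b_j\le2b_k+\pr\mu{\al_k^\vee}\le2\cdot3^\ell\sigma(\xi)+\sigma(\xi')\le3^{\ell+1}\sigma(\xi').$$
This proves the claim. As $|\pr{\al_j}\xi|\le6$, it follows that $\pr\gamma\xi\le6nc\,3^N\sigma(\xi)=\sigma(\xi)$.
\end{proof}

\begin{propo}\label{prop:avg}
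Let $\mu=\lam-\sum b_i\al_i$ be a dominant weight of $V$.
\begin{enumerate}
\item[\rm(1)] $m(\mu')\lesssim m(\mu)$ for every weight $\mu'\ge\mu$ of $V$.
\item[\rm(2)] $m(\mu)\asymp H(b_1+1,\dots,b_n+1)\big/\prod_i(b_i+1)$.
\end{enumerate}
\end{propo}

\begin{proof}
(1) Write $\mu'=\mu+\gamma$, so that $0\le\gamma_i\le b_i$. By Lemma~\ref{lem:room}, $\nu=\mu-\sum\lfloor c\gamma_i\rfloor\al_i$ is a weight of $V$, and $\nu=\mu+c(\mu-\mu')+O(1)$. Now apply Proposition~\ref{prop:Harn}, with the roles of $\mu$ and $\mu'$ interchanged.

(2) The number $H(b_1+1,\dots,b_n+1)$ is the sum of the $m(\mu+\gamma)$ over all $\gamma\in\Z\Phi$ with $0\le\gamma_i\le b_i$. By (1), it is $\lesssim m(\mu)\prod(b_i+1)$. If $0\le\gamma_i\le cb_i/2$ for all $i$, then $\mu+\gamma$ and $\mu+2\gamma$ are weights of $V$, by Lemma~\ref{lem:room}. Proposition~\ref{prop:Harn} with $\ep=1$ then gives $m(\mu)\lesssim m(\mu+\gamma)$. The number of these $\gamma$ is $\asymp\prod(b_i+1)$, and the opposite inequality follows.
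\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}(2)$]
Put $b_i'=\max(1,b_i)$. For $t>1$ we have $J(t)=\{i:b_i'\ge t\}$. Proposition~\ref{prop:avg}(2) and Lemma~\ref{lem:doub} give $m(\mu)\asymp H(b')/\prod b_i'$. The numerator is given by Proposition~\ref{prop:box}. Since $b_i'\lesssim p$, Lemma~\ref{lem:adm}(2) shows that the denominator is
$$\prod_i b_i'=\exp\int_1^\infty|J(t)|\,\frac{dt}t\asymp\exp\int_\cT|J(t)|\,\frac{dt}t.\qedhere$$
\end{proof}

\section{Maximal weight multiplicities and representation growth}\label{sec:appl}

In this section $G$ is simple.

\begin{proof}[Proof of Corollary~$\ref{cor:max}$]
(1) Let $\mu_0$ be the least dominant weight in $\lam+\Z\Phi$. It is zero or minuscule, and it is a weight of $V$. By Proposition~\ref{prop:avg}(1), $M(\lam)\asymp m(\mu_0)$. Write $\mu_0=\lam-\sum b_i\al_i$. The inverse Cartan matrix has positive entries and $\mu_0=O(1)$, so $b_i+1\asymp\|\lam\|$ for all $i$. Proposition~\ref{prop:avg}(2) and Lemma~\ref{lem:doub} now give
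$$M(\lam)\asymp H(\|\lam\|)/\|\lam\|^n,\qquad H(\|\lam\|)\asymp\dim V.$$
The integral formula follows from Proposition~\ref{prop:cube} and Lemma~\ref{lem:adm}(2).

(2) By (1), it is enough to consider $\dim V$. An infinite-dimensional module $L_\C(\eta)$ has Gelfand--Kirillov dimension at least $h^\vee-1$. Indeed, its Gelfand--Kirillov dimension is half the dimension of a non-zero nilpotent orbit \cite[Kapitel 10]{Ja2}, and the minimal orbit has dimension $2h^\vee-2$ \cite{Wa}.

Let $[s,t]\subset\cT$, where $s<\|\lam\|$ and $t/s$ exceeds a suitable constant. We show that $g_I(s)\ge h^\vee-1$. Put $\Psi=\Psi_I(s)$, and let $\zeta\in\R\Psi$ satisfy $\pr\zeta{\al^\vee}=x_\al$ for $\al\in\Psi$. Then $|\zeta|\lesssim s$, whereas $|x_\al|>4t$ for $\al\notin\Psi$. So $z=(\lam+\rho-\zeta)/p$ has integer pairing with $\al^\vee$ precisely when $\al\in\Psi$. Choose $\nu\in X(T)$ such that, for positive $\al\in\Psi$, the number $\pr{z+\nu}{\al^\vee}$ is positive if $x_\al>0$ and negative otherwise. This is possible because these signs are those of a chamber of $\Psi$. By Theorem~\ref{thm:known}(6),
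$$g_I(s)=\GK L_\C(z+\nu-\rho).$$
Suppose that this number is $0$. Since $\ba(w)$ is at most the length of $w$, we then have $\Psi=\Phi$, and $x_\al>0$ for all $\al>0$. As $\lam$ is $p$-restricted, this gives $\pr{\lam+\rho}{\al_i^\vee}=x_{\al_i}\le s$ for all $i$, contrary to $s<\|\lam\|$. So $g_I(s)\ge h^\vee-1$.

By Lemma~\ref{lem:adm}(2), such intervals $[s,t]$ cover $[1,\|\lam\|]$ apart from a set of bounded measure for $dt/t$. The lower bound now follows from Theorem~\ref{thm:main}(1).

It remains to show that the exponent is best possible. In type $A_n$, take $\lam=a\om_1$. In the other types there is a weight $\eta$ with rational coordinates and $\GK L_\C(\eta)=h^\vee-1$. Indeed, the Joseph ideal \cite{Jo} has rational central character, and by Duflo's theorem it is the annihilator of a simple highest weight module. For large $p$, let $\lam$ be the $p$-restricted weight congruent to $\eta$ modulo $p$. Since $\eta$ is not dominant integral, $\|\lam\|\asymp p$. The rank of a matrix cannot increase under reduction modulo $p$. So \eqref{eq:Shap} and \eqref{eq:GK} give $\dim L(\lam)\lesssim p^{h^\vee-1}$.
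\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:growth}$]
Since $\ba(w_I(t))$ is at most the number of positive roots in $\Psi_I(t)$, we have $g_I(t)\ge\#\{\al>0:|x_\al|>t\}$. The first assertion follows from Theorem~\ref{thm:main}(1) and Lemma~\ref{lem:adm}(2).

By Weyl's dimension formula, $\dim L(\lam)\le\|\lam\|^N$, and $N=nh/2$. Counting the weights with $\|\lam\|\le\min(k^{1/N},p)$ gives the lower bound for $R_k(G)$. Clearly $R_k(G)\le p^n$. So it remains to prove that $R_k(G)\lesssim k^{2/h}$.

Given $\lam$, choose roots $\beta^1,\dots,\beta^n$ in turn, so that $|x_{\beta^j}|$ is minimal among the roots outside the span of $\beta^1,\dots,\beta^{j-1}$. Put $d_0=1$ and $d_j=\max(1,|x_{\beta^j}|)$. For $0\le j<n$, put $u_j=\lfloor\log_2(d_{j+1}/d_j)\rfloor\in\N$, and let $N_j$ be the number of positive roots in the span of $\beta^1,\dots,\beta^j$. By the first assertion,
$$\dim L(\lam)\gtrsim\prod_{j=0}^{n-1}(d_{j+1}/d_j)^{N-N_j}.$$
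For $0<j<n$, the roots in this span form a proper parabolic subsystem of rank $j$. Its components have Coxeter number less than $h$, so $2N_j\le jh-1$. Hence $\dim L(\lam)\le k$ implies that
\begin{equation}\label{eq:count}
\sum_{j=0}^{n-1}(n-j)u_j\le\frac2h\log_2k-\frac1h\sum_{j=1}^{n-1}u_j+O(1).
\end{equation}

The roots $\beta^j$ and the residues $x_{\beta^j}$ determine $\lam$ up to boundedly many possibilities. So the number of $\lam$ with given $u_0,\dots,u_{n-1}$ is $\lesssim2^{\sum(n-j)u_j}$. Summing over those $u_0$ which satisfy \eqref{eq:count}, we obtain a bound $\lesssim k^{2/h}2^{-(u_1+\dots+u_{n-1})/h}$. The sum of this over $u_1,\dots,u_{n-1}\in\N$ is $\lesssim k^{2/h}$.
\end{proof}

When the bound on the multiplicities is fixed, the relation with characteristic $0$ becomes exact for large $p$. The infinite-dimensional modules occurring in the next statement were classified by Mathieu \cite{Ma}.

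\begin{propo}\label{prop:bdd}
Let $d\ge1$, and let $p$ be sufficiently large in terms of $\Phi$ and $d$. A $p$-restricted weight $\lam$ satisfies $M(\lam)\le d$ if and only if it is the reduction, modulo a prime above $p$, of a weight $\eta$ with algebraic coordinates such that all weight multiplicities of $L_\C(\eta)$ are at most $d$.
\end{propo}

\begin{proof}
Let $\mathfrak a\subset R$ be the ideal generated by the minors of size $d+1$ of all the matrices $B_\beta$. By \eqref{eq:Shap}, in either characteristic the multiplicities are at most $d$ exactly when the highest weight is a zero of $\mathfrak a$. The reduction of a zero is a zero. Conversely, the finitely generated ring $R/\mathfrak a$ becomes flat over $\Z$ after inverting some positive integer. For $p$ not dividing this integer, every point of ${\rm Spec}(R/\mathfrak a)$ over $\mathbb F_p$ is a specialization of a closed point of the generic fibre.
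\end{proof}

We end with some remarks on the use of Theorem~\ref{thm:main}.

\begin{remar}\label{rem:A}
Let $G={\rm SL}_{n+1}$ and $\lam+\rho=(z_1,\dots,z_{n+1})$. For $t\in\cT$, call $i$ and $j$ equivalent if $z_i-z_j$ is within distance $t$ of $p\Z$. In each equivalence class, alter the $z_i$ by multiples of $p$ so that they lie within distance $t$ of one another. Then apply Schensted insertion to them, in increasing order of $i$. By \cite[\S4]{BX},
$$g_I(t)=\binom{n+1}2-\sum_c\binom c2,$$
where $c$ runs over the lengths of the columns of all the resulting tableaux. To obtain $g_J(t)$, do the same in each block of the Levi subgroup and add the results.

For example, let $n=2$ and $\lam=a_1\om_1+a_2\om_2$, with $d=a_1+a_2+2-p>0$. Then $g_I(t)=3$ for admissible $t<d$, and $g_I(t)=2$ for admissible $t\ge d$. We recover the familiar estimates $\dim L(\lam)\asymp p^2d$ and $M(\lam)\asymp d$.
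\end{remar}

\begin{remar}
If $p=0$, then $w_J(t)$ is always a longest element. Part (1) of Theorem~\ref{thm:main} becomes Weyl's dimension formula up to a constant, and part (2) reads
$$m_\lam(\mu)\asymp\prod_{\al>0}\min\bigl(\pr{\lam+\rho}{\al^\vee},\,1+b_\al\bigr)\Big/\prod_{i}(1+b_i).$$
Here $b_\al$ is the least of the $b_i$ for which $\al_i$ occurs in $\al$.
\end{remar}

\begin{remar}
The centralizer of the image of $T$ in ${\rm GL}(V)$ has dimension $\sum_\mu m_\lam(\mu)^2$. This equals $\dim V$ precisely when the image is a regular torus. The module $V$ has $\lesssim\|\lam\|^n$ weights. So Corollary~\ref{cor:max}(1) and the Cauchy--Schwarz inequality show that, for every $p$-restricted $\lam$,
$$\dim C_{{\rm GL}(V)}(T)\asymp(\dim V)^2/\|\lam\|^n.$$
\end{remar}

\begin{remar}\label{rem:St}
Let $\lam=\sum p^i\lam_i$ be any dominant weight, where the $\lam_i$ are $p$-restricted and $k$ of them are non-zero. By Steinberg's tensor product theorem, $\dim L(\lam)=\prod\dim L(\lam_i)$. Also $m_\lam(\mu)$ is the sum of the products $\prod m_{\lam_i}(\mu_i)$ over all expressions $\mu=\sum p^i\mu_i$. Hence Theorem~\ref{thm:main} determines these numbers up to a factor $C^k$, with $C$ depending only on $\Phi$. A restricted irreducible module has $O(1)$ weights in each class modulo $pX(T)$, so we may choose $C$ such that the sum has at most $C^k$ non-zero terms. In particular,
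$$\prod_iM(\lam_i)\le M(\lam)\le C^k\prod_iM(\lam_i).$$
\end{remar}

\end{document}
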